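\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}

\title{Finiteness theorems for intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finiteness theorem of Grove, Petersen and Wu holds with a lower bound on the second intermediate Ricci curvature $\Ric_2$ in place of the sectional curvature. We also bound the second Betti number of noncollapsed $n$-manifolds under a lower bound on $\Ric_{n-2}$. By Perelman's examples, neither index can be raised. As applications, we characterize Euclidean space by volume growth and obtain a diameter sphere theorem.
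\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of the lower sectional curvature bound is needed in the topological finiteness theorems for noncollapsed manifolds.

We begin with the history of the problem. For $1\le k\le n-1$, a Riemannian $n$-manifold satisfies $\Ric_k\ge k\kappa$ if
\[
\sec(u,e_1)+\dots+\sec(u,e_k)\ge k\kappa
\]
for all orthonormal vectors $u,e_1,\dots,e_k$. Let $\mathcal M_k(n,D,v)$ be the family of closed connected $n$-manifolds with $\Ric_k\ge-k$, diameter $\le D$ and volume $\ge v>0$. These families increase with $k$, from a sectional curvature bound at $k=1$ to a Ricci curvature bound at $k=n-1$.

For $k=1$, Cheeger \cite{Ch} bounded the lengths of closed geodesics from below. Grove and Petersen \cite{GP} proved finiteness of homotopy types, and Grove, Petersen and Wu \cite{GPW} proved finiteness of homeomorphism types for $n\ne3$. Perelman's stability theorem covers every dimension (see \cite{K}, and \cite{Leb} for a bi-Lipschitz version).

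For $k=n-1$ the answer depends on the dimension. Zhu \cite{Z} showed that $\mathcal M_2(3,D,v)$ has finitely many homotopy types. By geometrization it then has finitely many homeomorphism types. On the other hand, Perelman \cite{P} constructed metrics of positive Ricci curvature on connected sums of arbitrarily many copies of $\mathbb CP^2$, with bounded diameter and volume bounded below. Their products with a torus show that, for every $n\ge4$ and suitable $D,v$, the second Betti number is unbounded on $\mathcal M_{n-1}(n,D,v)$.

Between these extremes, Reiser and Wraith \cite{RW} showed that Gromov's bound on Betti numbers \cite{G}, which involves no volume assumption, fails for $\Ric_k>0$ when $k\ge\lfloor n/2\rfloor+2$. To our knowledge, neither topological finiteness nor a bound on $b_2$ was known for $\mathcal M_k(n,D,v)$ with any $2\le k\le n-2$. Our first result determines the largest $k$ for which finiteness holds in every dimension.

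\begin{theorem}\label{thm:finite}
For $n\ge4$, the family $\mathcal M_2(n,D,v)$ contains only finitely many homeomorphism types. For $n\ge5$, it contains only finitely many diffeomorphism types.
\end{theorem}

Perelman's examples lie in $\mathcal M_3(4,D,v)$, so $\Ric_2$ cannot be replaced by $\Ric_3$. The second result determines, in each dimension, the largest $k$ for which $b_2$ is bounded.

\begin{theorem}\label{thm:b2}
For $n\ge4$ there is a constant $C(n,D,v)$ such that
\[
b_2(M;\mathbb F)\le C(n,D,v)
\]
for every $M\in\mathcal M_{n-2}(n,D,v)$ and every field $\mathbb F$.
\end{theorem}

The same proof shows that the growth of Betti numbers under a lower bound on $\Ric_3$ is confined to dimension four.

\begin{corollary}\label{cor:ric3}
For $n\ge5$, the total Betti number over any field is bounded on $\mathcal M_3(n,D,v)$ by a constant depending only on $n,D,v$.
\end{corollary}

We turn to complete noncompact manifolds. When $\Ric\ge0$, put
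\[
v_\infty(M):=\lim_{R\to\infty}\frac{\vol B(p,R)}{R^n}.
\]

\begin{theorem}\label{thm:open}
Let $M$ be a complete noncompact $n$-manifold, $n\ge4$, with $\Ric\ge0$ and $v_\infty(M)\ge v>0$.
\begin{enumerate}
\item If $\Ric_2\ge0$, then $M$ is diffeomorphic to $\R^n$.
\item If $\Ric_{n-2}\ge0$, then $b_2(M;\mathbb F)\le C(n,v)$ for every field $\mathbb F$.
\end{enumerate}
\end{theorem}

Menguy's four-manifold \cite{Me} has $\Ric>0$, Euclidean volume growth and infinite $b_2$. Together with its products with $\R^{n-4}$, it shows that neither index in Theorem \ref{thm:open} can be raised.

We also treat the case of almost maximal diameter. The corresponding statement for Ricci curvature is false \cite{A2,O}.

\begin{theorem}\label{thm:sphere}
For $n\ge4$ and $v>0$ there is $\e(n,v)>0$ such that every closed $n$-manifold with $\Ric_2\ge2$, volume $\ge v$ and diameter $>\pi-\e(n,v)$ is homeomorphic to $S^n$.
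\end{theorem}

All of these results rest on the following theorem. A smooth function is called \emph{$k$-convex} if its Hessian has positive trace on every tangent $k$-plane. A \emph{$k$-convex domain} is a compact connected smooth domain $\Omega$ carrying a $k$-convex function which is negative in the interior and vanishes, with nonzero differential, on $\partial\Omega$.

\begin{theorem}\label{thm:convex}
There is $c=c(n,v)>0$ with the following property. Let $M$ be a complete $n$-manifold with $\Ric_k\ge-k$ and $\vol B(p,1)\ge v$. Then for every $0<r\le1$ there is a $k$-convex domain $\Omega$ with
\[
\bar B(p,cr)\subset\operatorname{int}\Omega,\qquad \Omega\subset B(p,r).
\]
In particular, $\Omega$ has a handle decomposition with indices $\le k-1$.
\end{theorem}

For $k=1$, such domains are obtained by averaging distance functions (see \cite{K}). Averaging does not give Theorem \ref{thm:convex}, because $\Ric_k$ controls the Hessian of a distance function only on $k$-planes perpendicular to its gradient. For strictly positive $\Ric_k$, handle estimates of this kind go back to Sha \cite{Sha}, Wu \cite{Wu} and Shen \cite{Sh}. They use the positivity to create strict convexity. Here the volume has to create it.

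Our starting point is the work of Mitsuishi and Yamaguchi \cite{MY} on obtuse constants, which develops the arguments of \cite{Ch,GP}. They test a pair of nearby points against points \emph{far away}. If no far point made an obtuse angle with the pair, all far points would lie over a thin band of directions and the volume would be small. We apply this test to a small set $A$ which obstructs the existence of a $k$-convex function. The distance function from such a set has Laplacian at most about $(n-1-k)/d_A$, whereas noncollapsing forces the value $(n-1)/d_A$ at far points. Triangle comparison, which is not available for $k\ge2$, is never used on $M$.

\medskip
The paper is organized as follows. Section \ref{sec:pre} collects the results that we quote. In Section \ref{sec:convex} we carry out the test by far points and prove Theorem \ref{thm:convex}. Theorem \ref{thm:finite} is proved in Section \ref{sec:finite}. In Section \ref{sec:betti} we push cycles off the singular strata of a limit space and apply the slicing theorem of \cite{CN} to obtain Theorem \ref{thm:b2} and Corollary \ref{cor:ric3}. Section \ref{sec:open} treats volume growth. Section \ref{sec:sphere} contains the proof of Theorem \ref{thm:sphere} and a conjecture on the cases that we leave open.

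\section{Preliminaries}\label{sec:pre}

Manifolds are connected and complete unless they are described as domains. We write $|x,y|$ for the distance and $d_A$ for the distance function from a closed set $A$.

\subsection{Basics of $k$-convexity}
By averaging over subsets of a frame, $\Ric_k\ge k\kappa$ implies $\Ric_l\ge l\kappa$ for every $l\ge k$. In particular, the Bishop--Gromov inequality applies.

On a compact set, $k$-convexity is preserved by $C^2$-small perturbations. A nondegenerate critical point of a $k$-convex function has index $\le k-1$. Hence a $k$-convex domain has a handle decomposition with indices $\le k-1$.

Fix a smooth convex function $\mathrm{rmax}:\R^2\to\R$ whose partial derivatives are nonnegative with sum $1$, such that $0\le\mathrm{rmax}-\max\le1/4$, with $\mathrm{rmax}(a,b)=\max(a,b)$ when $|a-b|\ge1$. If $f$ and $h$ are $k$-convex, then so is $\mathrm{rmax}(f,h)$.

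\subsection{Limit spaces and tangent cones}
A \emph{noncollapsing sequence} is a pointed Gromov--Hausdorff convergent sequence $(M_i,p_i)\to(X,p)$ of $n$-manifolds with $\Ric_k\ge-k$ and $\inf_i\vol B(p_i,1)>0$. We realize the convergence in a common proper metric space. For an open subset $U$ of that space, we put $U_i:=U\cap M_i$.

We call the sequence a \emph{blow-up sequence} if, in addition, $\Ric_k\ge-k\kappa_i$ with $\kappa_i\to0$, and $X$ has Euclidean volume growth. If we magnify a noncollapsing sequence by factors tending to infinity, about points at bounded distance from $p_i$, then a subsequence is a blow-up sequence.

For a metric cone $T=\R^m\times C$, we write points as $(x,z)$ and denote by $\rho$ the distance of $z$ from the vertex of $C$. The set $V:=\{\rho=0\}=\R^m$ is called the \emph{spine}. We allow $C$ to split further. A sequence converging to $T$ is always pointed at the vertex $o$.

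We use the following facts.

\smallskip\noindent
{\bf (L1)} \cite{CC0,CC1} Volume converges along a noncollapsing sequence. If a blow-up sequence has a limit in which $r^{-n}\mathcal H^n(B(p,r))$ is constant, then the limit is a metric cone with vertex $p$. All tangent cones of $X$ are metric cones. A tangent cone of $\R^m\times C$ at a point outside $V$ has the form $\R^{m+1}\times C'$.

\smallskip\noindent
{\bf (L2)} Let $f_i\to f$ be uniformly Lipschitz and $h_i\to h$ continuous, both converging locally uniformly. If $\Delta f_i\le h_i$ weakly near each compact subset of an open set $W\subset X$ for large $i$, then $\Delta f\le h$ weakly on $W$. This follows from the convergence of Dirichlet forms \cite{AH}. A Lipschitz function on $X$ with $\Delta f\le-\e<0$ near a point has no local minimum there, by the strong minimum principle \cite{BB}. On $\R^m\times C$, a smooth function of $(x,\rho)$ satisfies, where $\rho>0$,
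\begin{equation}\label{eq:lap}
\Delta=\Delta_x+\partial_\rho^2+\frac{n-m-1}{\rho}\,\partial_\rho .
\end{equation}

\smallskip\noindent
{\bf (L3)} Suppose that a blow-up sequence converges to $\R^{n-2}\times Y$. Then $Y$ is a nonnegatively curved Alexandrov surface \cite{Gi,LS} without boundary \cite{CC1}. It has quadratic area growth, so it is homeomorphic to $\R^2$. The points of $Y$ whose cone angle is below a fixed number less than $2\pi$ form a closed discrete set. Hence the Reifenberg theorem \cite[Appendix 1]{CC1} gives a closed discrete set $S\subset Y$ with the following property. Each point of $\R^{n-2}\times(Y\setminus S)$ has a neighborhood homeomorphic to $\R^n$ which admits open embeddings into $M_i$ converging to the inclusion. Their images contain balls of a fixed radius about points converging to the given point. If $Y$ is a cone, $S$ contains at most the vertex.

\smallskip\noindent
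{\bf (L4)} The slicing theorem of Cheeger and Naber \cite{CN}, which needs only a lower Ricci curvature bound, has the following sequential form. In the situation of (L3), there are smooth maps $u_i:B(p_i,2)\to\R^{n-2}$ converging to the projection, and values $a_i\to0$, with this property. Whenever $x_i\in u_i^{-1}(a_i)\cap B(p_i,1/2)$ and $s_i\to0$, a subsequence of $(s_i^{-1}M_i,x_i)$ converges to a product $\R^{n-2}\times Y'$, and $A_i(u_i-a_i)$ converges to the projection onto $\R^{n-2}$ for suitable $A_i\in GL(n-2)$.

\subsection{Uniformly contractible families}

\begin{theorem}[\cite{GPW,F,Pe}]\label{thm:top}
Let $\mathcal C$ be a Gromov--Hausdorff precompact family of closed Riemannian $n$-manifolds, $n\ge4$, all of whose limits have finite covering dimension. Suppose that there are $C,r_0>0$ such that, in each member, every ball of radius $r\le r_0$ is contractible in the concentric ball of radius $Cr$. Then:
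\begin{enumerate}
\item $\mathcal C$ contains only finitely many homeomorphism types;
\item if $M_i\in\mathcal C$ converges to $X$, then $M_i$ is homotopy equivalent to $X$ for large $i$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

We first describe the sets which obstruct $k$-convex functions. The following notion appears in the work of White \cite{Wh}.

\begin{definition}
A closed set $A\subset M$ is \emph{$k$-minimal at $a\in A$} if, whenever $g$ is smooth near $a$ and $g|_A$ has a local maximum at $a$, there is a $k$-plane $P\subset T_aM$ with $\tr_P\Hess g\le0$.
\end{definition}

The next lemma is a Hahn--Banach argument of the kind used by Harvey and Lawson \cite{HL}. No curvature assumption is involved.

\begin{lemma}\label{lem:HB}
Let $E$ and $E'$ be disjoint compact subsets of a compact set $K\subset M$. Then one of the following holds.
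\begin{enumerate}
\item Some $f\in C^\infty(M)$ is $k$-convex on $K$, negative on $E$ and positive on $E'$.
\item Some nonempty compact set $A\subset K$ is $k$-minimal at all its points.
\item Some compact set $A\subset K$ meets $E'$ and is $k$-minimal at all points of $A\setminus E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the compact space of tangent $k$-planes at points of $K$. To $f\in C^\infty(M)$ assign the continuous function on $\mathcal G\sqcup E\sqcup E'$ given by $(\tr_P\Hess f,\,-f|_E,\,f|_{E'})$. If (1) fails, the image of this linear map misses the open cone of positive functions. Hence there are nonnegative measures $\mu,\nu,\nu'$ on $\mathcal G,E,E'$, not all zero, such that
\begin{equation}\label{eq:HB}
\int\tr_P\Hess f\,d\mu=\int f\,d\nu-\int f\,d\nu'\qquad(f\in C^\infty(M)).
\end{equation}
Let $A$ be the projection of $\supp\mu$ to $K$. By \eqref{eq:HB}, $\nu=\nu'$ outside $A$. Since $E\cap E'=\emptyset$, both measures are supported in $A$. Thus $A\ne\emptyset$. If $\nu'\ne0$, then $A$ meets $E'$. If $\nu'=0$, then the choice $f=1$ gives $\nu=0$. It therefore suffices to show that $A$ is $k$-minimal at every $a\in A\setminus\supp\nu$.

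Suppose that $g$ is $k$-convex at $a$ and that $g|_A$ has a local maximum $g(a)=0$. After subtracting $d_a^4$, we may assume that the maximum is strict. Choose small concentric balls $B'\Subset B$ about $a$, disjoint from $\supp\nu$, such that $g$ is $k$-convex on $B$ and $g<-\e<0$ on $A\cap(\bar B\setminus B')$. Let $\zeta\ge0$ be supported in $B$ and equal to $1$ on $B'$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$.

Near each point of $A$, the function $f:=\zeta\,\chi(g+\e)$ equals either $\chi(g+\e)$ or $0$. So $\tr_P\Hess f\ge0$ on $\supp\mu$, with strict inequality over a neighborhood of $a$. The left side of \eqref{eq:HB} is then positive, while the right side is nonpositive. This is a contradiction.
\end{proof}

For smooth minimal submanifolds, estimates like the following one are due to Heintze and Karcher \cite{HK}. See \cite{Cha} for a version with intermediate Ricci curvature.

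\begin{lemma}\label{lem:HK}
Suppose that $\Ric_k\ge-k\kappa$ with $\kappa\ge0$. Let $A\subset M$ be closed, and let $W\subset M\setminus A$ be an open set each point of which has a nearest point in $A$ at which $A$ is $k$-minimal. Then, weakly on $W$,
\[
\Delta d_A\le\frac{n-1-k}{d_A}+(n-1)\kappa\,d_A .
\]
\end{lemma}

\begin{proof}
The function $d_A$ is locally semiconcave on $W$. It is therefore twice differentiable almost everywhere, and the singular part of its Laplacian is nonpositive. So it suffices to estimate $\Delta\psi(x)$ for a smooth function $\psi$ with $\psi\le d_A$ near $x\in W$ and $\psi(x)=d_A(x)=:t$.

Let $\gamma:[0,t]\to M$ be a minimal geodesic to $x$ from a nearest point $a$ at which $A$ is $k$-minimal. Then $\nabla\psi(x)=\gamma'(t)$ and $\Hess\psi(\gamma',\gamma')\le0$. For $w\perp\gamma'(0)$, let $w(s)$ be its parallel extension along $\gamma$, and put $K_w(s):=\langle R(w,\gamma')\gamma',w\rangle$.

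A point $y$ near $a$ can be written uniquely as $\exp_{\gamma(s_0)}w(s_0)$ with $s_0$ and $w$ small. Let $\ell(y)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}w(s)$, $s_0\le s\le t$, and set
\[
g(y):=\psi(\exp_xw(t))-\ell(y).
\]
Then $g\le0$ on $A$ near $a$, and $g(a)=0$. The first and second variation formulas give
\[
\nabla g(a)=\gamma'(0),\qquad
\Hess g(w,w)=\Hess\psi(w(t),w(t))+\int_0^tK_w\,ds .
\]
Apply $k$-minimality to $e^{\Lambda g}$. We obtain $k$-planes on which $\Hess g+\Lambda\,dg\otimes dg$ has nonpositive trace. As $\Lambda\to\infty$, they subconverge to a $k$-plane $P\perp\gamma'(0)$ with $\tr_P\Hess g\le0$.

Take an orthonormal basis $e_1,\dots,e_{n-1}$ of $\gamma'(0)^\perp$ whose first $k$ vectors span $P$. We have shown that
\[
\sum_{j\le k}\Hess\psi(e_j(t),e_j(t))\le-\int_0^t\sum_{j\le k}K_{e_j}\,ds .
\]
For $j>k$, the variation field $(s/t)e_j(s)$, which fixes $a$, gives
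\[
\Hess\psi(e_j(t),e_j(t))\le\frac1t-\int_0^t\frac{s^2}{t^2}K_{e_j}\,ds .
\]
Adding these inequalities, we find
\[
\Delta\psi(x)\le\frac{n-1-k}{t}
-\int_0^t\Big[\Big(1-\frac{s^2}{t^2}\Big)\sum_{j\le k}K_{e_j}
+\frac{s^2}{t^2}\Ric(\gamma',\gamma')\Big]ds .
\]
The integrand is at least $-(n-1)\kappa$.
\end{proof}

\begin{remark}
Suppose that $\kappa=1$, $r\le1$, and that $A\subset B(p,r)$ is nonempty, compact and $k$-minimal everywhere. Some level set $\{d_A=s\}$ with $r<s<2r$ has area at most $C(n)r^{n-1}$. Integrating Lemma \ref{lem:HK} from this level gives $\vol B(p,1)\le C(n)r^k$. This is the counterpart of the estimate for the volume of far points in \cite{MY}. For a closed geodesic and $k=1$, it is Cheeger's lemma.
\end{remark}

We need a version for sets with boundary, which we prove in a limit cone.

\begin{lemma}\label{lem:limit}
Let a blow-up sequence converge to a cone $T=\R^m\times C$ with $m\le k$. Let $E\subset V$ be closed. If $m=k$, assume that $V\setminus E$ has no bounded component. Let $A_i\subset M_i$ be compact sets converging to a compact set $A$. Suppose that $A_i$ is $k$-minimal outside a set $E_i$, and that all limit points of the $E_i$ lie in $E$. Then $A\subset E$.
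\end{lemma}

\begin{proof}
Let $W\subset T\setminus A$ be the open set of points all of whose nearest points in $A$ lie outside $E$. By Lemma \ref{lem:HK} and (L2), we have $\Delta d_A\le(n-1-k)/d_A$ on $W$. By the minimum principle, there is then no point $y\in W$ with $\rho(y)>0$ and no smooth function $\psi$ of $(x,\rho)$ such that
\begin{equation}\label{eq:touch}
\psi\le d_A\ \text{ near }y,\qquad\psi(y)=d_A(y),\qquad
\Delta\psi(y)>\frac{n-1-k}{d_A(y)} .
\end{equation}

\emph{Step 1.} We show that $A\subset V$. Suppose not. For large $\Lambda$, every maximum point on $A$ of
\[
F:=\sqrt{|x|^2+(\rho+\Lambda)^2}
\]
lies outside $V$. Let $a$ be such a point, and put $\psi:=F-F(a)$. This function is $1$-Lipschitz and nonpositive on $A$, so $\psi\le d_A$.

The point $a$ lies in a flat half-space $\R^m\times(\text{ray of }C)$. In that half-space, $F$ increases with unit speed along a ray $y_t$ starting at $a$. Hence $\psi(y_t)=d_A(y_t)=t$. Every nearest point of $y_t$ in $A$ maximizes $F$, so $y_t\in W$. By \eqref{eq:lap},
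\[
\Delta\psi=\frac mF+\frac{(n-m-1)(\rho+\Lambda)}{\rho F}\ge\frac{n-1}{F}.
\]
Since $F(y_t)=F(a)+t$, the far point $y_t$ satisfies \eqref{eq:touch} when $t$ is large. This is impossible.

\emph{Step 2.} Let $m<k$, and suppose that $a\in A\setminus E$. Take $y=(a,z)$ with $\rho(y)>0$, and $\psi=\rho$. The only nearest point of $y$ in $A$ is $a$, and $\Delta\rho=(n-m-1)/\rho$. So \eqref{eq:touch} holds, a contradiction.

\emph{Step 3.} Let $m=k$. We claim that $A\setminus E$ is open in $V$. Otherwise we can choose $b\in V\setminus A$ so close to a point of $A\setminus E$ that a nearest point $a\in A$ of $b$ lies outside $E$. Put $r:=|a-b|$, and for $0<|x-b|<r$ set
\[
\psi:=\sqrt{\rho^2+(r-|x-b|)^2}\le d_A .
\]
If $x$ lies in the open segment from $b$ to $a$, then equality holds at $y=(x,z)$, and $a$ is the only nearest point of $y$. By \eqref{eq:lap},
\[
\Delta\psi\ge\frac{n-k}{\psi}-\frac{k-1}{|x-b|}.
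\]
Thus \eqref{eq:touch} holds when $y$ is close to $a$ and $\rho(y)>0$. This proves the claim.

Now $A\setminus E$ is bounded, and it is both open and closed in $V\setminus E$. By the assumption on $E$, it is empty.
\end{proof}

\begin{proposition}\label{prop:sep}
Let $M_i\to T$ and $E$ be as in Lemma \ref{lem:limit}. Let $E_i,E_i'\subset K_i$ be compact subsets of $B(p_i,R)$, with $R$ fixed. Suppose that all limit points of the $E_i$ lie in $E$, and that no limit point of the $E_i'$ does. Then, for large $i$, there is a smooth function which is $k$-convex on $K_i$, negative on $E_i$ and positive on $E_i'$.
\end{proposition}

\begin{proof}
The sets $E_i$ and $E_i'$ are disjoint for large $i$. If the conclusion fails, then along a subsequence we are always in case (2) or always in case (3) of Lemma \ref{lem:HB}. We may assume that the resulting sets $A_i$ converge to a nonempty compact set $A$. In case (2), Lemma \ref{lem:limit} with the empty set in place of $E$ gives $A=\emptyset$. In case (3), it gives $A\subset E$, although $A$ contains a limit point of the $E_i'$. Both are contradictions.
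\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Suppose that $(M_i,p_i,r_i)$ are counterexamples with constants $c_i\to0$. We may assume that $k$ is fixed. The Bishop--Gromov volume ratio at $p_i$ is monotone, and on radii $\le1$ it lies between a positive constant and $1$. The interval $[c_ir_i,r_i]$ has logarithmic length tending to infinity. By the pigeonhole principle, there are $s_i$ and $R_i\to\infty$ with
\[
[s_i/R_i,\ s_iR_i]\subset[c_ir_i,\ r_i]
\]
such that the oscillation of the ratio on the smaller interval tends to zero. By (L1), a subsequence of $(s_i^{-1}M_i,p_i)$ converges to a metric cone with vertex $o$.

Apply Proposition \ref{prop:sep} with $m=0$ and $E=\{o\}$ to the sets which, in the original metric, are
\[
K_i=\bar B(p_i,s_i),\qquad E_i=\bar B(p_i,c_ir_i),\qquad E_i'=\{d_{p_i}=s_i\}.
\]
Let $f$ be the resulting function. After adding a small constant, we may assume that $0$ is a regular value. The component of $\{f\le0\}\cap K_i$ containing $E_i$ is a $k$-convex domain with the required inclusions. This contradicts the choice of $M_i$.
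\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

When $k=2$, the domains of Theorem \ref{thm:convex} are homotopy equivalent to graphs. We combine this with Anderson's volume argument for short loops \cite{A1}.

\begin{proposition}\label{prop:contr}
There is $c'=c'(n,v)>0$ such that, if $\Ric_2\ge-2$ and $\vol B(p,1)\ge v$, then $B(p,c'r)$ is contractible in $B(p,r)$ for every $0<r\le1$.
\end{proposition}

\begin{proof}
Let $\Omega$ be given by Theorem \ref{thm:convex}, and put $s:=cr$. Then $\Omega$ is aspherical and $\pi_1(\Omega,p)$ is free. Let $\tilde p$ be a lift of $p$ to the universal cover of $\Omega$. Since $\bar B(p,s)\subset\operatorname{int}\Omega$, the Bishop--Gromov inequality gives
\[
\vol B(\tilde p,s)\le C_0s^n,\qquad\vol B(p,s/2)\ge c_0s^n,
\]
where $C_0,c_0>0$ depend only on $n,v$. Fix an integer $N>C_0/c_0$.

Suppose that a loop at $p$ of length $\le s/(2N)$ represents a nontrivial element $\alpha\in\pi_1(\Omega,p)$. Then $\alpha$ has infinite order. Lifting minimal geodesics from $p$, we obtain a measurable set $Q\subset B(\tilde p,s/2)$ which projects injectively onto a subset of full measure in $B(p,s/2)$. The sets $Q,\alpha Q,\dots,\alpha^{N-1}Q$ are disjoint and lie in $B(\tilde p,s)$. Hence $Nc_0\le C_0$, a contradiction.

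The group $\pi_1(B(p,s/(6N)),p)$ is generated by loops of length $\le s/(2N)$. So the inclusion $B(p,s/(6N))\to\Omega$ is trivial on fundamental groups. Since $\Omega$ is aspherical, this inclusion is null-homotopic. Take $c':=c/(6N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By the Bishop--Gromov inequality, $\mathcal M_2(n,D,v)$ is precompact, its limits have Hausdorff dimension $\le n$, and all its unit balls have volume bounded below in terms of $n,D,v$. Proposition \ref{prop:contr} and Theorem \ref{thm:top}(1) give finiteness of homeomorphism types. A closed topological manifold of dimension $\ge5$ has only finitely many smooth structures up to diffeomorphism \cite{KS}. This gives the second statement.
\end{proof}

\section{Second Betti numbers}\label{sec:betti}

Theorem \ref{thm:b2} and Corollary \ref{cor:ric3} follow from the next local statement, applied with $R=D+1$.

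\begin{theorem}\label{thm:local}
Let $n\ge4$, $\Ric_{n-2}\ge-(n-2)$ and $\vol B(p,1)\ge v$. Then, over any field and for $j\le2$, the map
\[
H_j(B(p,R))\to H_j(B(p,R+1))
\]
has rank at most $C(n,v,R)$. If $n\ge5$ and $\Ric_3\ge-3$, the same holds for all $j$.
\end{theorem}

In this section, the homology and cohomology of subsets of $M_i$ have coefficients in a field which may depend on $i$.

\subsection{Pushing cycles off the spine}

\begin{proposition}\label{prop:push}
Let a blow-up sequence converge to a cone $T=\R^m\times C$ with $m\le k$. Let $H:=V$ if $m<k$. If $m=k$, let $H$ be a closed half-space of $V$ whose boundary contains $o$. Then there are $R>0$ and a compact set $K\subset T\setminus H$ with the following property. For every neighborhood $U$ of $K$ and all large $i$, each $j$-cycle in $B(p_i,1)$ with $j\le n-k$ is homologous in $B(p_i,R)$ to a cycle in $U_i$.
\end{proposition}

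\begin{proof}
Apply Theorem \ref{thm:convex} after rescaling. Since $T$ is a cone, the volume hypothesis is uniform in the scale. We obtain $R$ and, for large $i$, $k$-convex domains $\Omega_i\subset B(p_i,R)$ containing $\bar B(p_i,2)$ in their interiors.

Put $E:=H\setminus B(o,3/2)$. When $m=k$, the set $V\setminus E$ is connected and unbounded. For $\eta>0$, let $E_i$ be the set of points of $\Omega_i$ within distance $\eta$ of $E$. We claim that, for some $\eta>0$ and all large $i$, there is a function $f$ which is $k$-convex on $\Omega_i$ and satisfies
\[
f<0\ \text{ on }E_i,\qquad f>2\ \text{ on }\bar B(p_i,1).
\]
Otherwise we could let $\eta\to0$ along a subsequence and contradict Proposition \ref{prop:sep}. Fix such an $\eta$, and set
\[
K:=\{y\in T:\ 2\le|o,y|\le R,\ d_E(y)\ge\eta\}.
\]
This set is disjoint from $H$.

Fix a large $i$, and let $h$ be the defining function of $\Omega_i$. Choose $\e>0$ with $h<-\e$ on $\bar B(p_i,2)$, and then $\Lambda$ with $\Lambda\e>\max_{\Omega_i}f+2$. The function
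\[
G:=\mathrm{rmax}\big(f,\Lambda(h+\e)\big)
\]
is $k$-convex. It equals $\Lambda\e$ on $\partial\Omega_i$ and is smaller in the interior. We perturb it slightly, away from the boundary, to a Morse function with $1$ as a regular value.

The set $N:=\{G\ge1\}$ contains $\bar B(p_i,1)$. It is obtained from a collar of $\partial\Omega_i$ by attaching handles of index $\ge n-k+1$. Hence each $j$-cycle $\beta$ in $B(p_i,1)$ is homologous in $N$ to a cycle in $\partial\Omega_i$. Cover $N$ by the relatively open sets
\[
N':=N\cap\{h<-\e\}\supset\bar B(p_i,1),\qquad
N'':=N\setminus\bar B(p_i,2)\supset\partial\Omega_i .
\]
By the Mayer--Vietoris sequence, $\beta$ is homologous to a cycle in $N'\cap N''$. On $N'$ we have $f>0$, so this cycle avoids both $E_i$ and $\bar B(p_i,2)$. All limit points of the sets $\Omega_i\setminus(E_i\cup\bar B(p_i,2))$ lie in $K$, and the proposition follows.
\end{proof}

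\subsection{From points to compact sets}
Consider a noncollapsing sequence with limit $X$. For open sets $U\subset U'$ of the ambient space, put
\[
\rk_j(U,U'):=\limsup_{i\to\infty}\ \operatorname{rank}\big(H_j(U_i)\to H_j(U_i')\big).
\]
A compact set $K\subset X$ is \emph{$j$-finite} if each neighborhood $U'$ of $K$ contains a neighborhood $U$ of $K$ with $\rk_j(U,U')<\infty$. It is \emph{$j$-acyclic} if $U$ can always be chosen with $\rk_j(U,U')=0$.

The next two lemmas are versions of classical arguments, the first of Wilder and Gromov \cite{G}, the second of Vietoris and Begle.

\begin{lemma}\label{lem:wilder}
Let $W\subset X$ be open. If every point of $W$ is $j$-finite for all $j\le J$, then so is every compact set $K\subset W$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=-1$ being trivial. Fix a neighborhood $U'$ of $K$. Call a compact set $L\subset K$ good if it has a neighborhood $U$ with $\rk_j(U,U')<\infty$. Since $K$ is a finite union of good sets, it suffices to show that the union of two good sets $L^1,L^2$ is good.

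Let $U^1,U^2$ be the corresponding neighborhoods. By induction, $L^1\cap L^2$ has a neighborhood $O$ with $\rk_{j-1}(O,U^1\cap U^2)<\infty$. Choose neighborhoods $O^a\subset U^a$ of $L^a$ with $O^1\cap O^2\subset O$. Naturality of the Mayer--Vietoris sequence gives
\[
\rk_j(O^1\cup O^2,U')\le\rk_{j-1}(O,U^1\cap U^2)+\rk_j(U^1,U')+\rk_j(U^2,U').\qedhere
\]
\end{proof}

Let $\sigma_i\in H^j(B(p_i,R_i))$, where $R_i\to\infty$. We say that $\sigma$ \emph{vanishes near} a compact set $K\subset X$ if $K$ has a neighborhood $U$ with $\sigma_i|_{U_i}=0$ for all large $i$.

\begin{lemma}\label{lem:vietoris}
Let $j\in\{1,2\}$, and let $W\subset X$ be open and contractible. Suppose that $\sigma$ vanishes near every point of $W$. If $j=2$, suppose also that every point of $W$ is $1$-acyclic. Then $\sigma$ vanishes near every compact set $K\subset W$.
\end{lemma}

\begin{proof}
Let $K_1\subset W$ be a compact neighborhood of $K$, and let $K'\subset W$ be the image of a contraction of $K_1$. By compactness, there are $r>0$ and $0<\e<r/20$ such that the following holds for large $i$ and all $x\in M_i$ within distance $\e$ of $K'$. The class $\sigma_i$ vanishes on $B(x,r)$, and, if $j=2$, each $1$-cycle in $B(x,10\e)$ bounds in $B(x,r/2)$.

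By an $\e$-chain we mean a linear combination of ordered tuples of points, each tuple having diameter $\le\e$. Cutting the contraction into short time steps, we find $\delta>0$ such that every $\delta$-cycle of degree $j$ in $K_1$ bounds an $\e$-chain in $K'$. Choose a bounded neighborhood $U$ of $K$ with $\bar U\cap X\subset K_1$.

Let $i$ be large, and let $\beta$ be a finely subdivided singular $j$-cycle in $U_i$. The vertices of its simplices form a cycle $\beta^0$ in the above sense. Move these vertices to nearby points of $K_1$, fill the resulting $\delta$-cycle in $K'$, and move the filling back to $M_i$. Adding a prism, we see that $\beta^0$ bounds a $2\e$-chain $\tau$ in $M_i$ whose vertices are close to $K'$.

Realize each edge of $\tau$ by a minimal geodesic. If $j=2$, realize each triangle by a singular chain which fills its three edges inside a ball of radius $r/2$ about its first vertex. For the very small simplices of $\beta^0$, use geodesic simplices, so that the realization of $\beta^0$ is homologous to $\beta$. The boundary of each $(j+1)$-simplex of $\tau$ is now realized by a cycle in one of the balls $B(x,r)$ above. Hence $\sigma_i(\beta)=0$. As the coefficients form a field, $\sigma_i|_{U_i}=0$.
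\end{proof}

\subsection{The stratum of codimension two}
From now on, $k=n-2$.

\begin{proposition}\label{prop:codim2}
Let a blow-up sequence converge to a cone $T=\R^{n-2}\times C$. Let $R_i\to\infty$ and $j\in\{1,2\}$. Then $H_j(B(p_i,1))\to H_j(B(p_i,R_i))$ is zero for all large $i$.
\end{proposition}

We prove this first for $j=1$ and then for $j=2$. The case $j=1$ has the following consequence for every noncollapsing sequence:
\begin{equation}\label{eq:acyclic}
\text{a point with a tangent cone }\R^{n-2}\times C\text{ is $1$-acyclic.}
\end{equation}
Indeed, suppose that such a point $x=\lim x_i$ is not $1$-acyclic. Let $r_\nu\to0$ be scales which give the tangent cone. There is $r>0$ such that, for each $\nu$, the map $H_1(B(x_i,r_\nu))\to H_1(B(x_i,r))$ is nonzero for infinitely many $i$. Choosing such an index $i_\nu$ large enough, we obtain a blow-up sequence $(r_\nu^{-1}M_{i_\nu},x_{i_\nu})$ which contradicts the proposition.

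The following lemma propagates vanishing along the spine. For $j=2$, its proof uses \eqref{eq:acyclic}.

\begin{lemma}\label{lem:propagate}
Let a blow-up sequence converge to $X=\R^{n-2}\times Y$, and let $\sigma_i\in H^j(B(p_i,R_i))$ with $j\in\{1,2\}$. If $\sigma$ vanishes near every point of $\{0\}\times Y$, then it vanishes near every compact subset of $X$.
\end{lemma}

\begin{proof}
Let $Z\subset X$ be the closed set of points near which $\sigma$ does not vanish. By (L3), $X$ is contractible and $Z\subset\R^{n-2}\times S$. In view of Lemma \ref{lem:vietoris}, it suffices to show that $Z$ is empty.

Suppose that $Z$ meets $\R^{n-2}\times\{y\}$, and let $q$ be a point of this intersection nearest to $(0,y)$. Let $B\subset\R^{n-2}$ be the open ball about $0$ of radius $|(0,y),q|>0$. Choose an open disc $O\subset Y$ with $O\cap S=\{y\}$, and put
\[
Q:=(\R^{n-2}\setminus B)\times\{y\},\qquad W:=(\R^{n-2}\times O)\setminus Q .
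\]
The set $W$ is disjoint from $Z$. It is contractible, because it is star-shaped about $(0,y)$ once $(O,y)$ is identified with $(\R^2,0)$. By Lemma \ref{lem:vietoris}, for each large $\nu$ and all sufficiently large $i$, the class $\sigma_i$ vanishes on
\[
\{x\in M_i:\ |x,q|\le\nu^{-1/2},\ d_Q(x)\ge\nu^{-2}\}.
\]
Let $q_i\to q$. Since $q\in Z$, the class $\sigma_i$ is nonzero on $B(q_i,1/\nu)$ for infinitely many $i$. Choose an index $i_\nu$ with both properties, so large that $(\nu M_{i_\nu},q_{i_\nu})$ converges to the tangent cone $T=\R^{n-2}\times T_yY$.

Under this rescaling, $Q$ converges to a closed half-space $H$ of the spine. For the new sequence, $\sigma$ vanishes near every compact subset of $T\setminus H$. Since $j\le2=n-k$, Proposition \ref{prop:push} shows that $\sigma_{i_\nu}$ vanishes on every cycle in the unit ball for large $\nu$. This contradicts the choice of $i_\nu$.
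\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:codim2}]
Suppose the contrary. After passing to a subsequence, there are classes $\sigma_i\in H^j(B(p_i,R_i))$ which are nonzero on $B(p_i,1)$. By (L3), $\sigma$ vanishes near each point of $T\setminus V$.

We begin with an observation. Suppose that a blow-up sequence converges to $\R^{n-2}\times Y$, and that continuous maps $w_i$ converge to the projection onto $\R^{n-2}$. Then every point $(0,y)$ in the domain of convergence is a limit of zeros of $w_i$. For $y\notin S$, transfer a small disc in $\R^{n-2}\times\{y\}$ to $M_i$ by (L3) and use the Brouwer degree. The general case follows because $Y\setminus S$ is dense.

Take $u_i$ and $a_i$ from (L4), and put $N_i:=u_i^{-1}(a_i)\cap B(p_i,1/2)$. By the observation, $o$ is a limit of points of $N_i$. Set
\[
s_i:=\inf\{s>0:\ \sigma_i\text{ is nonzero on }B(x,s)\text{ for some }x\in N_i\}.
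\]
Then $s_i\le2$, and $s_i>0$ because $M_i$ is smooth.

If $s_i$ is bounded away from zero along a subsequence, then for that subsequence $\sigma$ vanishes near $o$. It therefore vanishes near every point of $\{0\}\times C$. By Lemma \ref{lem:propagate}, $\sigma_i$ vanishes on $B(p_i,1)$ for large $i$, a contradiction.

Hence $s_i\to0$. Choose $x_i\in N_i$ such that $\sigma_i$ is nonzero on $B(x_i,2s_i)$. Any limit point of the $x_i$ lies in both $V$ and $\{0\}\times C$, so $x_i\to o$. By (L4), a subsequence of $(s_i^{-1}M_i,x_i)$ converges to a product $\R^{n-2}\times Y'$. By the observation, each point of $\{0\}\times Y'$ is a limit of points of $N_i$. In the rescaled metric, $\sigma_i$ vanishes on the ball of radius $1/2$ about each point of $N_i$. Lemma \ref{lem:propagate} now shows that $\sigma_i$ vanishes on the ball of radius $2$ about $x_i$ for large $i$. This is again a contradiction.
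\end{proof}

\subsection{The remaining strata}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $0\le m\le n-2$, consider the following assertion.

\smallskip\noindent
$(\ast_m)$ For every blow-up sequence converging to a cone $\R^m\times C$, every $R_i\to\infty$ and every $j\le2$, the rank of $H_j(B(p_i,1))\to H_j(B(p_i,R_i))$ is bounded for large $i$.

\smallskip
Assertion $(\ast_m)$ implies that, for every noncollapsing sequence, each point with a tangent cone $\R^m\times C$ is $j$-finite for $j\le2$. The argument is the one given for \eqref{eq:acyclic}, with $i_\nu$ chosen so that the rank exceeds $\nu$.

Proposition \ref{prop:codim2} gives $(\ast_{n-2})$. Let $m<n-2=k$, and assume $(\ast_{m+1})$. By (L1), every point of $T\setminus V$ is $j$-finite for $j\le2$. By Lemma \ref{lem:wilder}, so is the compact set $K$ of Proposition \ref{prop:push}. That proposition says that the image of $H_j(B(p_i,1))$ in $H_j(B(p_i,R_i))$ is contained in the image of $H_j(U_i)$, for any neighborhood $U$ of $K$ and large $i$. This proves $(\ast_m)$.

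By induction, $(\ast_0)$ holds. Thus every point of every limit space $X$ is $j$-finite for $j\le2$. If the first statement of the theorem failed, there would be a noncollapsing sequence along which the rank tends to infinity. This contradicts Lemma \ref{lem:wilder} applied to $\bar B(p,R)\subset X$.

Finally, let $n\ge5$ and $\Ric_3\ge-3$. Then $\Ric_{n-2}\ge-(n-2)$, so all points of $X$ are $j$-finite for $j\le2$. A $3$-convex domain has no homology in degrees $\ge3$. Hence Theorem \ref{thm:convex} shows that all points of $X$ are $j$-acyclic for $j\ge3$. Lemma \ref{lem:wilder} now applies in every degree.
\end{proof}

\section{Volume growth}\label{sec:open}

\begin{proof}[Proof of Theorem \ref{thm:open}]
For every $r>0$, the rescaled manifold $r^{-1}M$ satisfies the same curvature condition, and its unit ball about $p$ has volume $\ge v$.

For (2), Theorem \ref{thm:local} shows that the image of $H_2(B(p,r))$ in $H_2(M)$ has dimension $\le C(n,v)$ for all $r$. These images increase and exhaust $H_2(M)$.

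For (1), Proposition \ref{prop:contr} shows that $M$ is simply connected. By Theorem \ref{thm:convex}, every compact set lies in a connected domain $\Omega$ with handles of index $\le1$. After cancelling handles, $\Omega$ is a smooth closed ball $B$ with finitely many $1$-handles attached.

The manifold $M\setminus\operatorname{int}B$ is simply connected. So the cores of the $1$-handles can be homotoped, relative to their endpoints, into a collar of $\partial B$. Since $n\ge4$, general position turns this homotopy into an isotopy. An ambient isotopy therefore moves $\Omega$ into a slightly enlarged copy of $B$.

Thus every compact subset of $M$ lies in an open set diffeomorphic to $\R^n$. By the theorem of Brown and Stallings (see \cite{Mi}), $M$ is diffeomorphic to $\R^n$.
\end{proof}

\section{Almost maximal diameter}\label{sec:sphere}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
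Suppose that $M_i$ are counterexamples whose diameters tend to $\pi$. They satisfy $\Ric\ge n-1$. By the almost maximal diameter theorem of Cheeger and Colding \cite{CC0}, a subsequence converges to the spherical suspension $X$ of a length space. By Proposition \ref{prop:contr} and Theorem \ref{thm:top}(2), $M_i$ is homotopy equivalent to $X$ for large $i$.

The space $X$ is the union of two contractible open sets with path-connected intersection. Hence $M_i$ is simply connected, and all cup products of classes of positive degree vanish, over every field. By Poincar\'e duality, $M_i$ is a homology sphere over every field, and so it is a homotopy sphere. The theorems of Smale and Freedman show that it is homeomorphic to $S^n$, a contradiction.
\end{proof}

We have not decided whether $\mathcal M_3(n,D,v)$ has finitely many homotopy types when $n\ge5$. For Betti numbers, we expect the following.

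\begin{conjecture}\label{conj}
For $j\le n-k$, the Betti number $b_j$ is bounded on $\mathcal M_k(n,D,v)$.
\end{conjecture}

The case $k=1$ is contained in Gromov's theorem \cite{G}. Theorem \ref{thm:local} gives the cases $j\le2$ with $k\le n-2$, and all cases with $k\le3$ and $n\ge5$. Proposition \ref{prop:push} is available in every degree $j\le n-k$. What we lack for $j\ge3$ is a substitute for Proposition \ref{prop:codim2} on the strata of codimension at most $j$.

\end{document}
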